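\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Per}{Per}

\title[Brill-Noether theory in a very general Jacobian]{The Brill-Noether theorem for all curves in a very general Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

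\begin{document}

\begin{abstract}
Let $C$ be a very general complex curve of genus $g$, and let $D$ be any smooth curve with a nonconstant map to the Jacobian of $C$. We prove that, for all $r$ and $d$, the dimension of $W^r_d(D)$ is at most the Brill-Noether number computed with the genus of $C$. For $g\ge 7$ we also show that every curve in the Jacobian of gonality at most $g+1-\sqrt g$ is a translate of a multiple of $C$. The proofs combine a Hodge-theoretic trace, which carries special divisors from $D$ to $C$, with the Ax-Schanuel theorem for periods.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g\ge 2$, with Jacobian $J$ and Abel-Jacobi map $u\colon C\to J$. The line bundles of degree $d$ on $C$ with at least $r+1$ sections form a closed subset $W^r_d(C)$ of $\Pic^d(C)$, of expected dimension
$$\rho(g,r,d)=g-(r+1)(g-d+r).$$
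The basic theorem of the subject says that this expectation is correct.

\begin{thm}\label{t:bn}
Suppose $g-d+r\ge 0$. For a general curve $C$ of genus $g$, the locus $W^r_d(C)$ is empty if $\rho(g,r,d)<0$, and has dimension $\rho(g,r,d)$ otherwise.
\end{thm}

\noindent The lower bound is due to Kempf \cite{kempf} and Kleiman-Laksov \cite{kl}, and the upper bound to Griffiths-Harris \cite{gh}.

The Jacobian contains many curves other than $C$, of arbitrarily large genus. Among them are the Brill-Noether curves, the loci $W^r_d(C)$ with $\rho=1$. Chan, L\'opez Mart\'in, Pflueger and Teixidor i Bigas \cite{clpt} studied their genera, and proposed to study finer invariants such as the gonality. More generally, one can ask which linear series occur on the curves in $J$. In this paper we show that the Griffiths-Harris bound holds for all of these curves at once.

\begin{thm}\label{t:main}
Let $C$ be a very general curve of genus $g\ge2$, and let $D$ be a smooth projective curve with a nonconstant map $\iota\colon D\to J$. Then for all $r,d\ge 0$,
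$$\dim W^r_d(D)\le \rho(g,r,d).$$
In particular, $W^r_d(D)$ is empty when $\rho(g,r,d)<0$.
\end{thm}

We stress that $g$ is the genus of $C$. The hypothesis on $D$ says only that $J$ is an isogeny factor of its Jacobian. The case $D=C$ shows that the bound is attained whenever $0\le\rho\le g$. By Theorems~\ref{t:bn} and~\ref{t:main}, if $D$ has a $g^r_d$ then so does $C$. Thus $C$ has the smallest gonality sequence of all curves mapping to $J$. For instance, $D$ has gonality at least $g/2+1$, and no plane model of degree less than $2g/3+2$. One cannot replace ``very general'' by ``general'' when $g\ge3$, since covers of elliptic curves are dense in $\cM_g$.

Curves in very general Jacobians have been studied mainly through their genus. For $g\ge4$, Bardelli and Pirola \cite{bp} proved that the curves of genus $g$ in $J$ are birational to $C$, and Marcucci \cite{marcucci} proved that all others have genus at least $2g-2$. Hyperelliptic curves in Jacobians were studied by Pirola \cite{pirola} and Naranjo-Pirola \cite{np}. For very general abelian varieties, Voisin \cite{voisin} and Martin \cite{martin} gave lower bounds on the gonality of curves, answering a question from \cite{bdelu}. Their theorems do not cover Jacobians of dimension $g\ge4$.

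Our method also shows that curves of small gonality in $J$ are rigidly determined by $C$.

\begin{thm}\label{t:rigid}
In the situation of Theorem~\ref{t:main}, suppose that $g\ge7$ and that $D$ has gonality at most $g+1-\sqrt g$. Then there are a morphism $\pi\colon D\to C$, an integer $n$ and a point $c\in J$ such that
$$\iota=n\cdot(u\circ\pi)+c.$$
\end{thm}

\noindent So an irreducible curve in $J$ is either a translate of $n\cdot u(C)$, and has gonality $\lfloor (g+3)/2\rfloor$, or it has gonality greater than $g+1-\sqrt g$.

Our strategy is to move special divisors from $D$ to $C$, although no map from $D$ to $C$ is given, and then to apply Theorem~\ref{t:bn}. The ingredients are as follows.

In Section~\ref{sec:periods} we deform a curve together with a holomorphic $1$-form, keeping the periods fixed. We show that the integrals of the form up to independent points of the Jacobian then vary independently. This rests on the Ax-Schanuel theorem of Bakker-Tsimerman \cite{bt} and Bl\'azquez-Sanz-Casale-Freitag-Nagloo \cite{bcfn}. The way we deduce a generic rank from it follows the work of Andr\'e-Corvaja-Zannier and Gao on the Betti map \cite{acz,gao}.

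In Section~\ref{sec:trace} we attach to a special divisor $Z$ on $D$ a divisor $E$ on $C$ and a linear map $H^0(D,Z)\to H^0(C,E)$. The result of Section~\ref{sec:periods} shows that this map sends nonconstant functions to nonconstant functions.

In Section~\ref{sec:monodromy} we let $Z$ move in a pencil of small degree. We prove that the moving points of $E$ are permuted by the full symmetric group, and we use this to match them with the points of $Z$. Section~\ref{sec:proofs} completes the proofs.

We leave two questions open. We do not know how far the bound in Theorem~\ref{t:rigid} can be raised, and in particular we do not determine the gonality of Brill-Noether curves. We also do not know whether Theorem~\ref{t:main} remains true with ramification imposed at general points of $D$.

\bigskip
\noindent{\bf Notational conventions.}
\begin{itemize}
\item We work over $\CC$. Unless they are given as subvarieties of $J$, curves are smooth, projective and connected. The gonality of a singular curve is that of its normalization.
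\item A curve is \emph{very general} if its moduli point lies on no proper subvariety of $\cM_g$ defined over $\overline\QQ$.
\item We write $\Omega=H^0(C,K_C)=H^0(J,\Omega^1_J)$. For a divisor $Z$ on $D$, we regard $H^0(D,Z)$ as a space of rational functions.
\item The fibers of families $\cC,\cD,\cJ$ are denoted $C,D,J$. To \emph{shrink} a variety is to replace it by a dense Zariski open subset.
\end{itemize}

\section{Relative periods along isoperiodic deformations}\label{sec:periods}

This section proves Proposition~\ref{p:submersion}, which is the only place where transcendence theory enters.

\begin{defn}
A \emph{family of differentials} consists of a smooth irreducible variety $\Sigma$, a family $\cC\to\Sigma$ of curves of genus $g$ whose moduli map $\Sigma\to\cM_g$ is dominant, and a nowhere zero algebraic section $\omega$ of the Hodge bundle. A tangent vector $\xi$ of $\Sigma$ is \emph{isoperiodic} if it is tangent to a holomorphic disc along which the periods of $\omega$ are constant.
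\end{defn}

Since the moduli map is dominant, the monodromy group of $H_1(C,\ZZ)$ has finite index in $\Sp_{2g}(\ZZ)$. It is therefore Zariski dense in $\Sp_{2g}$.

Let $\cJ\to\Sigma$ be the family of Jacobians, and put $M(\Sigma)=\cJ(\Sigma)\otimes\QQ$. For a section $x$ of $\cJ$, the function $y_x=\int_0^x\omega$ is defined locally, up to a period of $\omega$. If $\xi$ is isoperiodic, the derivative
$$\xi(x):=dy_x(\xi)$$
is therefore well defined. It is additive in $x$, so it extends to a linear form on $M(\Sigma)\otimes\CC$.

\begin{defn}
Let $\Lambda\subseteq M(\Sigma)$ be a subspace with a basis of sections $x_1,\dots,x_n$. We write $\mu(\Lambda)$ for the dimension of the image of $\Sigma$ in the moduli space of tuples $(C,\omega,x_1,\dots,x_n)$. It does not depend on the basis.
\end{defn}

\begin{prop}\label{p:submersion}
Suppose that $\mu(\Lambda')\ge 2g+\dim\Lambda'$ for every subspace $\Lambda'\subseteq\Lambda$. Then on a dense Zariski open subset of $\Sigma$, the $2g$ periods of $\omega$ and the functions $y_{x_1},\dots,y_{x_n}$ have linearly independent differentials. In particular, an element of $\Lambda\otimes\CC$ that is killed by all isoperiodic vectors at one point of this subset is zero.
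\end{prop}

We first recall the Ax-Schanuel theorem. Consider an admissible graded-polarizable variation of integral mixed Hodge structure on a smooth irreducible variety $T$. Let $V$ be its flat bundle, with the canonical algebraic structure, and fix $t_0\in T$. Let $\widehat G_T$ be the Zariski closure of the monodromy group, and $G_T$ its identity component. In the bundle of linear isomorphisms $V_t\to V_{t_0}$, let $\mathcal L$ be the flat leaf through the identity. The Zariski closure $P$ of $\mathcal L$ is a $\widehat G_T$-torsor over $T$.

\begin{thm}[{\cite[Theorem 1.3]{bt}; see also \cite[Theorem A]{bcfn}}]\label{t:as}
Let $X\subseteq P$ be an algebraic subvariety, and let $U$ be a component of $X\cap\mathcal L$ whose image is Zariski dense in $T$. Then $\dim X-\dim U\ge\dim G_T$.
\end{thm}

\begin{lemma}\label{l:orbit}
Let $s$ be an algebraic section of $V$. Suppose that $s$ is flat along an embedded polydisc $F\ni t_0$ that is Zariski dense in $T$. Then
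$$\dim T-\dim F\ge\dim\big(G_T\cdot s(t_0)\big).$$
\end{lemma}

\begin{proof}
Let $X\subseteq P$ consist of the isomorphisms that send $s(t)$ to $s(t_0)$. Each nonempty fiber of $X\to T$ is a torsor under the stabilizer of $s(t_0)$, so
$$\dim X\le\dim T+\dim G_T-\dim\big(G_T\cdot s(t_0)\big).$$
Parallel transport lifts $F$ to $X\cap\mathcal L$. Theorem~\ref{t:as} gives $\dim X\ge\dim F+\dim G_T$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:submersion}]
Let $\mathbb L$ be the local system on $\Sigma$ with fibers
$$\Big\{(v,a)\in\operatorname{Lie}J\times\ZZ^n:\ \exp v=\sum a_ix_i\Big\}.$$
It is an extension of $\ZZ^n$ by $H_1=H_1(C,\ZZ)$, and it underlies the admissible variation of the $1$-motive $[\ZZ^n\to\cJ]$. The rule $(v,a)\mapsto\omega(v)$ defines an algebraic section $s$ of the flat bundle dual to $\mathbb L$. In a flat frame, $s$ is a map $\Per$ to $\CC^{2g+n}$, whose coordinates are the functions in the statement. We must show that $\Per$ has generic rank $2g+n$.

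The algebraic monodromy group $G$ of $\mathbb L$ is $\Hom(\Lambda,H_1)\rtimes\Sp_{2g}$, as we now recall. The kernel of the surjection $G\to\Sp_{2g}$ is a subrepresentation defined over $\QQ$, so it is $\Hom(\Lambda/\Lambda_0,H_1)$ for a subspace $\Lambda_0$. For a section $x\in\Lambda_0$, the corresponding extension of $\QQ$ by $H_1\otimes\QQ$ has reductive monodromy, so it splits as a local system. By the theorem of the fixed part \cite{sz} it splits as a variation, which means that $x$ is torsion. Thus $\Lambda_0=0$.

The differential of $\Per$ is $\nabla s$, which is algebraic. Shrink $\Sigma$ so that its rank is constant. The local fibers of $\Per$ are then leaves of an algebraic foliation. By a theorem of Bonnet \cite{bonnet}, the Zariski closures of very general leaves of such a foliation are the fibers of a rational map. After shrinking again, this map is a smooth morphism and a topological fiber bundle. Let $T$ be a very general fiber, and let $F\subseteq T$ be a polydisc that is open in a leaf and Zariski dense in $T$. The rank of $\Per$ is $\dim\Sigma-\dim F$. By Lemma~\ref{l:orbit}, for $t_0\in F$,
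\begin{equation}\label{eq:rank}
\operatorname{rank}\Per\ \ge\ (\dim\Sigma-\dim T)+\dim\big(G_T\cdot s(t_0)\big).
\end{equation}
The image of $\pi_1(T)$ is normal in $\pi_1(\Sigma)$. So $G_T$ is a connected normal subgroup of $G$, defined over $\QQ$. There are two cases.

Suppose that $G_T$ has nontrivial image in $\Sp_{2g}$. Then it surjects onto $\Sp_{2g}$, and taking commutators with $\Hom(\Lambda,H_1)$ shows that $G_T=G$. The linear forms that are nonzero on $H_1$ make up a single $G$-orbit, of dimension $2g+n$, and $s(t_0)$ is one of them. So \eqref{eq:rank} gives the result.

Otherwise $G_T=\Hom(\Lambda/\Lambda',H_1)$ for a subspace $\Lambda'$, and the orbit of $s(t_0)$ has dimension $n-\dim\Lambda'$. The variation attached to $\Lambda'$ has finite monodromy on $T$, so it is constant on a finite \'etale cover of $T$. On this cover the polarized Jacobian and the sections in $\Lambda'$ are constant. The form $\omega$ is constant too, because it is algebraic and is constant on a lift of $F$. By the Torelli theorem, $T$ maps to a point in the moduli space defining $\mu(\Lambda')$. Hence
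$$\dim\Sigma-\dim T\ge\mu(\Lambda')\ge2g+\dim\Lambda',$$
and \eqref{eq:rank} again gives the result.
\end{proof}

\section{A trace map for special divisors}\label{sec:trace}

In this section we pass from divisors on $D$ to divisors on $C$. The main result is Proposition~\ref{p:transfer}.

We fix a smooth irreducible variety $B$, a family $\cC\to B$ of curves of genus $g$ whose Kodaira-Spencer map $\kappa_C$ is everywhere surjective, a second family of curves $\cD\to B$, and a morphism $\iota\colon\cD\to\cJ$ over $B$ that is nonconstant on each fiber.

The pullback $\iota^*\colon H^1(C,\CC)\to H^1(D,\CC)$ is a nonzero map of local systems with irreducible source, so it is injective. Define $\iota_*\colon H^0(D,K_D)\to\Omega$ by
$$\int_C\iota_*\eta\wedge\alpha=\int_D\eta\wedge\iota^*\alpha\qquad\text{for all }\alpha\in H^1(C,\CC).$$
The class $\iota_*\eta$ is holomorphic because it is orthogonal to $\Omega$.

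In any family of curves, Griffiths' formula says that $\langle\kappa(\xi),\eta\cdot\omega\rangle$ is a universal multiple of $\int\eta\wedge\nabla_\xi\omega$, for holomorphic forms $\eta$ and $\omega$. Since $\iota^*$ commutes with $\nabla$, we obtain
\begin{equation}\label{eq:adjoint}
\langle\kappa_D(\xi),\eta\cdot\iota^*\omega\rangle=\langle\kappa_C(\xi),\iota_*\eta\cdot\omega\rangle
\end{equation}
for all tangent vectors $\xi$ of $B$, all $\eta\in H^0(D,K_D)$ and all $\omega\in\Omega$.

\begin{defn}\label{d:E}
For an effective divisor $Z$ on $D$, let
$$\Omega_Z=\{\omega\in\Omega:\ \iota^*\omega\in H^0(D,K_D-Z)\}.$$
If $\Omega_Z\ne0$, let $E$ be the divisor of common zeros on $C$ of the forms in $\Omega_Z$.
\end{defn}

\begin{lemma}\label{l:trace}
If $\Omega_Z\neq0$, there is a linear map $H^0(D,Z)\to H^0(C,E)$, $h\mapsto f_h$, such that
$$\iota_*(h\,\iota^*\omega)=f_h\,\omega\qquad\text{for all }\omega\in\Omega_Z.$$
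\end{lemma}

\begin{proof}
Let $\omega,\omega'\in\Omega_Z$, so that $h\,\iota^*\omega$ and $h\,\iota^*\omega'$ are holomorphic. By \eqref{eq:adjoint}, the quadratic differentials
$$\iota_*(h\,\iota^*\omega)\cdot\omega'\qquad\text{and}\qquad\iota_*(h\,\iota^*\omega')\cdot\omega$$
have the same pairing with $\kappa_C(\xi)$, namely $\langle\kappa_D(\xi),h\,\iota^*\omega\cdot\iota^*\omega'\rangle$. Since $\kappa_C$ is surjective, they are equal. So the function $f_h=\iota_*(h\,\iota^*\omega)/\omega$ does not depend on $\omega\ne0$. Its product with every element of $\Omega_Z$ is holomorphic, so its poles are bounded by $E$.
\end{proof}

To show that this map is nondegenerate we will compare residues on $D$ and on $C$. We use the following classical variational formula.

\begin{lemma}\label{l:variation}
Let $(X_t,\eta_t)$ be a family of curves with nonzero holomorphic $1$-forms over a disc. Suppose that the periods of $\eta_t$ are constant, and that its zeros form disjoint sections $Q_j(t)$ of constant multiplicities $m_j$. Let $\dot y_j$ be the derivative at $t=0$ of $\int_{Q_1(t)}^{Q_j(t)}\eta_t$. Then for $q\in H^0(X_0,2K_{X_0})$,
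$$\langle\kappa(\partial_t),q\rangle=\sum_j\dot y_j\Res_{Q_j}(q/\eta_0).$$
\end{lemma}

\begin{proof}
Let $y=\int_{Q_1(t)}\eta_t$, a multivalued function on the total space. Since the periods are constant, $dy$ is single-valued. Away from the zeros, $\partial_t$ has a unique lift $\theta$ with $dy(\theta)=0$. Near $Q_j$, choose coordinates $(w,t)$ in which $y=y(Q_j(t))+w^{m_j+1}$, and let $\theta_j$ be the coordinate lift of $\partial_t$. On $X_0$, the vertical field $\theta_j-\theta$ equals $\dot y_j/\eta_0$. These fields form a cocycle representing $\kappa(\partial_t)$, and the Serre duality pairing is the sum of residues.
\end{proof}

Now fix an irreducible locally closed subvariety $\cX\subseteq\Pic^d(\cD/B)$ that dominates $B$. Assume that it consists of base point free line bundles with exactly $r+1\ge2$ sections, and that
$$b:=g-d+r\ge1.$$
Let $\delta=\dim\cX-\dim B$. Shrink $\cX$ so that it is smooth and its nonempty fibers over $B$ have dimension $\delta$. Let $\cY\to\cX$ be the $\PP^r$-bundle of effective divisors $Z$ in these classes.

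A general $Z$ is reduced and avoids the zeros of $d\iota$. So there is an irreducible variety $S$, \'etale over $\cY$, over which
$$Z=P_1+\dots+P_d$$
for disjoint sections $P_i$ of $\cD$ at which $\iota$ is unramified. Put $x_i=\iota(P_i)$. By Riemann-Roch, $Z$ imposes $d-r$ conditions on $H^0(D,K_D)$, so
$$\dim\Omega_Z\ge b.$$
Shrink $S$ so that $\dim\Omega_Z$ and $\deg E$ are constant. Let $\Sigma\to S$ be the bundle of nonzero forms $\omega\in\Omega_Z$. It is a family of differentials.

For $h\in H^0(D,Z)$ and any $\omega'\in\Omega$, define $c=c(h,\omega')\in\CC^d$ by
$$c_i=\Res_{P_i}(h\,\iota^*\omega').$$
Then $\sum c_i=0$. These numbers are also velocities. If we fix $D$ and move $Z$ to $Z+\operatorname{div}(1-\epsilon h)$, then a local computation gives
\begin{equation}\label{eq:velocity}
c_i=\frac{d}{d\epsilon}\Big|_{\epsilon=0}\int_0^{x_i}\omega'.
\end{equation}

\begin{lemma}\label{l:identity}
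Let $\xi$ be an isoperiodic vector at a general point of $\Sigma$. For each zero $z$ of $\omega$, let $\dot y_z$ be the derivative along $\xi$ of the integral of $\omega$ from one chosen zero to $z$. Then for all $h$ and $\omega'$,
$$\sum_{i=1}^dc_i\,\xi(x_i)=\sum_z\dot y_z\Res_z(f_h\,\omega').$$
\end{lemma}

\begin{proof}
Near a general point of $\Sigma$, the zeros of $\omega$ and of $\iota^*\omega$ have constant multiplicities. The periods of $\iota^*\omega$ are constant wherever those of $\omega$ are. So Lemma~\ref{l:variation} applies to both $(D,\iota^*\omega)$ and $(C,\omega)$. It identifies the left side with $\langle\kappa_D(\xi),h\,\iota^*\omega\cdot\iota^*\omega'\rangle$, and the right side with $\langle\kappa_C(\xi),f_h\,\omega\cdot\omega'\rangle$. These agree by \eqref{eq:adjoint} and Lemma~\ref{l:trace}.
\end{proof}

\begin{lemma}\label{l:residues}
At a general point of $S$, if $f_h\,\omega'$ has no residues, then $c(h,\omega')=0$.
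\end{lemma}

\begin{proof}
Let $\Lambda\subseteq M(\Sigma)$ be spanned by the differences $x_i-x_1$. We check the hypothesis of Proposition~\ref{p:submersion} for a subspace $\Lambda'$ of dimension $n'$, by bounding the fibers of the map defining $\mu(\Lambda')$.

In such a fiber, the point of $B$ varies in dimension at most $\dim B-(3g-3)$, and the class of $Z$ in at most $\delta$ further dimensions. Fix both. Then $\omega$ has finitely many possible values. The same holds for $n'+1$ independent integer combinations of $x_1,\dots,x_d$: a basis of $\Lambda'$, whose coefficients sum to zero, and $\sum x_i$, which is determined by the class of $Z$. Since $\iota$ is finite on $D$, a suitable set of $d-n'-1$ points $P_i$ determines the others up to finitely many choices. As $\dim\Sigma\ge\dim B+\delta+r+b$, we get
$$\mu(\Lambda')\ge 3g-3+r+b-(d-n'-1)=2g+n'+2(b-1)\ge 2g+n'.$$

Suppose now that $f_h\,\omega'$ has no residues. By Lemma~\ref{l:identity}, all isoperiodic vectors at a general point of $\Sigma$ over our point of $S$ kill $\sum c_ix_i\in\Lambda\otimes\CC$. By Proposition~\ref{p:submersion}, this element is zero. That is, $c\in R\otimes\CC$, where
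$$R=\Big\{a\in\QQ^d:\ \sum a_ix_i=0\text{ in }M(\Sigma)\Big\}.$$
On the other hand, differentiating a relation $a\in R$ and using \eqref{eq:velocity} gives $\sum a_ic_i=0$. Since $R\otimes\CC$ is stable under complex conjugation, it follows that $\sum|c_i|^2=0$.
\end{proof}

\begin{prop}\label{p:transfer}
For a general $Z\in\cY$, the divisor $E$ satisfies
$$h^0(C,E)\ge r+1\qquad\text{and}\qquad H^0(C,K_C-E)=\Omega_Z.$$
In particular $h^1(C,E)\ge g-d+r$.
\end{prop}

\begin{proof}
If $f_h$ is constant, then Lemma~\ref{l:residues} gives $c(h,\omega')=0$ for all $\omega'\in\Omega$. Since $\iota$ is unramified at the $P_i$, the function $h$ has no poles, so it is constant. Thus a complement to the constants in $H^0(D,Z)$ injects into $H^0(C,E)/\CC$. This proves the first claim.

By definition $\Omega_Z\subseteq H^0(C,K_C-E)$. Conversely, let $\omega'\in H^0(C,K_C-E)$. Since $|Z|$ is base point free, we may choose $h$ with a pole at every $P_i$. The form $f_h\,\omega'$ is holomorphic, so $c(h,\omega')=0$. Hence $\iota^*\omega'$ vanishes at every $P_i$.
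\end{proof}

\begin{cor}\label{c:dimension}
We have $\delta\le\rho(g,r,d)$.
\end{cor}

\begin{proof}
Work over a general point of $B$, so that $Z$ varies in dimension $\delta+r$ and $C$ satisfies Theorem~\ref{t:bn}. By Proposition~\ref{p:transfer}, $E$ determines $\Omega_Z$. This in turn determines $Z$ up to finitely many choices, because $Z\le\operatorname{div}(\iota^*\omega)$ for any nonzero $\omega\in\Omega_Z$. So $E$ also varies in dimension $\delta+r$.

Put $a'=h^0(C,E)\ge r+1$ and $b'=h^1(C,E)\ge b\ge1$. By Theorem~\ref{t:bn}, the divisors on $C$ with these invariants form a variety of dimension at most $(g-a'b')+(a'-1)$. Therefore
$$\delta+r\le g-1-a'(b'-1)\le g-1-(r+1)(b-1)=\rho(g,r,d)+r.\qedhere$$
\end{proof}

\section{The monodromy of a pencil of small degree}\label{sec:monodromy}

We keep the families of Section~\ref{sec:trace}, and now construct a map from $D$ to $C$. Throughout this section $g\ge7$, and $\cD\to B\times\PP^1$ is a family of complete base point free pencils of degree
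$$k\le g+1-\sqrt g.$$
Thus $r=1$, $d=k$, $\cY=B\times\PP^1$, and $b=g-k+1\ge\sqrt g$. For a general member $Z$ of the pencil, let $a'=h^0(C,E)$ and $b'=h^1(C,E)$. We have $b'\ge b$ by Proposition~\ref{p:transfer}, and $a'b'\le g\le b^2$ by Theorem~\ref{t:bn}. Hence
\begin{equation}\label{eq:small}
a'\le b\qquad\text{and}\qquad\deg E=g-1+a'-b'\le g-1.
\end{equation}

Choose a finite Galois extension of $\overline{\CC(B)}(t)$, with group $\Gamma$, over which the points of $Z$ and of $E$ are rational. After replacing $B$ by an irreducible variety \'etale over it, we may assume the following.
\begin{itemize}
\item The extension is given by a family of curves $\overline S\to B$ with $\overline S/\Gamma=B\times\PP^1$, ramified along disjoint sections.
\item The points of $Z$, and the distinct points of $E$, are given by morphisms $P_i\colon\overline S\to\cD$ and $z_j\colon\overline S\to\cC$.
\item The family $\cC$ has a section, so that $u$ is defined over $B$.
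\end{itemize}
We take $S$ to be an open subset of $\overline S$, and we write $z_j$ also for the section $u\circ z_j$ of $\cJ$.

Let $M=\cJ(\overline S)\otimes\QQ$, and write $[x]$ for the class of $x\in M$ modulo $\cJ(B)\otimes\QQ$. So $[x]=0$ means that $x$ is constant on the fibers of $\overline S\to B$. This holds for every $\Gamma$-invariant $x$, because maps from $\PP^1$ to $J$ are constant. Number the points of $E$ so that $z_1,\dots,z_\nu$ are the ones with $[z_j]\ne0$. By \eqref{eq:small}, $\nu\le g-1$.

\begin{lemma}\label{l:support}
A nontrivial linear relation among $[z_1],\dots,[z_\nu]$ has at least $g/2+1$ nonzero coefficients.
\end{lemma}

\begin{proof}
Differentiate the relation along a general fiber of $\overline S$, at a general point. We find that the points $z_j$ occurring in it fail to impose independent conditions on $\Omega$. Their sum therefore moves in a pencil, and Theorem~\ref{t:bn} applies.
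\end{proof}

\begin{lemma}\label{l:span}
Each $[x_i]$ lies in the span of $[z_1],\dots,[z_\nu]$.
\end{lemma}

\begin{proof}
For a set $I$ of at most $b$ points of $E$, let $\Lambda_I\subseteq M(\Sigma)$ be spanned by the differences of the $x_i$ and the differences of the points in $I$. Then $\dim\Lambda_I\le(k-1)+(b-1)=g-1$. Every subspace $\Lambda'\subseteq\Lambda_I$ satisfies
$$\mu(\Lambda')\ge\mu(0)\ge3g-3+b\ge 2g+(g-1).$$
So Proposition~\ref{p:submersion} applies to each of the finitely many spaces $\Lambda_I$.

Take a general point of $S$ and a nonconstant $h\in H^0(D,Z)$. For $\omega'\in\Omega$, let $e(\omega')$ be the vector of residues of $f_h\,\omega'$ at the points of $E$. By Lemma~\ref{l:residues}, the kernel of $e$ is $\Omega_Z$, so its image has dimension $g-b'$. By row reduction, the image has a basis of vectors with at most
$$\deg E-(g-b')+1=a'\le b$$
nonzero entries. If $e(\omega')$ is one of these vectors, then Lemma~\ref{l:identity} and Proposition~\ref{p:submersion} give
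$$\sum_ic_i(h,\omega')\,x_i=\sum_je_j(\omega')\,z_j\qquad\text{in }M\otimes\CC.$$
Both sides vanish for $\omega'\in\Omega_Z$. By linearity, the equality holds for all $\omega'\in\Omega$.

Let $R'\subseteq\QQ^k$ be the space of vectors $a$ such that $\sum a_i[x_i]$ lies in the span of the $[z_j]$. We have shown that all the vectors $c(h,\omega')$, at all general points of $S$, lie in $R'\otimes\CC$. Suppose that $a\in\QQ^k$ is orthogonal to $R'$. By \eqref{eq:velocity}, the section $\sum a_ix_i$ has derivative zero along the fibers of $\overline S$. So $\sum a_i[x_i]=0$. Then $a\in R'$, and hence $a=0$. Thus $R'=\QQ^k$.
\end{proof}

Since $[x_1]\ne0$, we have $\nu>0$. The sum of a $\Gamma$-orbit in $\{z_1,\dots,z_\nu\}$ is invariant, so by Lemma~\ref{l:support} each orbit has at least $g/2+1$ elements. Therefore $\Gamma$ is transitive on this set, and
\begin{equation}\label{eq:nu}
g/2+1\le\nu\le g-1,\qquad [z_1]+\dots+[z_\nu]=0.
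\end{equation}

The next proof uses the Reid-Tai computation of the order of vanishing of an invariant pluricanonical form. See \cite{kollar} for its use on quotients of abelian varieties.

\begin{lemma}\label{l:symmetric}
The image $\Gamma'$ of $\Gamma$ in the symmetric group of $\{z_1,\dots,z_\nu\}$ is the whole group.
\end{lemma}

\begin{proof}
We first find a transposition in $\Gamma'$. Let $S'$ be the quotient of $\overline S$ by the kernel of $\Gamma\to\Gamma'$. Let $\mathcal H\to B$ be the bundle of \emph{all} nonzero forms $\omega\in\Omega$, and consider the family of differentials $S'\times_B\mathcal H$. Let $\Lambda$ be the span of the differences of $z_1,\dots,z_\nu$. It is a rational representation of $\Gamma'$, of dimension $n\le g-2$. Here $\mu(0)=4g-3\ge2g+n$, so Proposition~\ref{p:submersion} applies to $\Lambda$.

Let $N\subseteq\mathcal H$ be a local level set of the periods through a general point. On $S'\times_BN$, each $x\in\Lambda$ defines a single-valued holomorphic form $dy_x$. At a general point, the forms given by a basis of $\Lambda$ are independent, and they do not all vanish on the fiber of $S'$. So there is a polydisc $\Delta\subseteq N$ of dimension $n-1$ such that their wedge product $\Phi$ is a nonzero holomorphic form of top degree on $S'\times_B\Delta$.

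The group $\Gamma'$ acts on $\Phi$ by signs. So $\Phi^{\otimes2}$ descends to a nonzero meromorphic bicanonical form on $\PP^1\times\Delta$. This form must have a pole, and the pole must lie along a branch section. Choose local coordinates $(w,\beta)$ on $S'\times_B\Delta$ above that section, with $\beta\in\Delta$, so that a generator $\gamma$ of the inertia group acts by $\gamma^*w=\zeta w$. Here $\zeta$ is a primitive $e$-th root of unity and $e\ge2$. The pole means that $\Phi$ vanishes to order less than $e-1$ along $w=0$.

Choose a basis of $\Lambda\otimes\CC$ whose forms satisfy $\gamma^*dy_l=\zeta^{m_l}dy_l$, with $0\le m_l<e$. In $dy_l$, the coefficients of $d\beta$ vanish to order at least $m_l$ in $w$, and the coefficient of $dw$ to order at least $m_l-1$. So $\Phi$ vanishes to order at least $\sum m_l-1$, and hence
$$\sum m_l<e.$$
Since $\Lambda$ is rational, its nonreal eigenvalues come in conjugate pairs. Each such pair contributes $e$ to this sum, and so do two eigenvalues $-1$. Therefore $\gamma-1$ has rank at most one on $\Lambda$. By \eqref{eq:nu}, each $[z_j]$ lies in the image of $\Lambda$, so any two of the classes $[\gamma z_j]-[z_j]$ are linearly dependent. If the nontrivial permutation $\gamma$ were not a transposition, this would give a nontrivial relation with at most four terms. As $g\ge7$, that contradicts Lemma~\ref{l:support}.

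Now join $z_j$ and $z_l$ by an edge whenever $\Gamma'$ contains their transposition. The components of this graph are permuted transitively, and each has at least two vertices. So there are at most $(g-1)/2$ of them. Let $\Gamma_1\subseteq\Gamma$ be the stabilizer of one component. The sum of the points in that component defines a map $\overline S/\Gamma_1\to\cJ$. The fibers of $\overline S/\Gamma_1$ have degree at most $(g-1)/2$ over $\PP^1$, so they carry a base point free linear series with $\rho<0$. By Corollary~\ref{c:dimension}, the map is constant on fibers. By Lemma~\ref{l:support}, the component has at least $g/2+1$ vertices. Since $\nu\le g-1$, the graph is connected, and its transpositions generate the symmetric group.
\end{proof}

\begin{prop}\label{p:map}
Over a general point of $B$, there are a morphism $\pi\colon D\to C$ and coprime integers $m>0$ and $n\ne0$ such that $m\iota-n(u\circ\pi)$ is constant. Moreover, $\pi$ is injective on a general member of the pencil.
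\end{prop}

\begin{proof}
By \eqref{eq:nu} and Lemma~\ref{l:symmetric}, the span of the $[z_j]$ is a nonzero quotient of the standard irreducible representation of the symmetric group. So \eqref{eq:nu} gives the only relation among the $[z_j]$. By Lemma~\ref{l:span} we may write $[x_1]=\sum a_j[z_j]$, and the $a_j$ are not all equal.

The orbit of $[x_1]$ has at most $k$ elements, and $k<2\nu$ by \eqref{eq:nu}. Unless all but one of the $a_j$ are equal, this orbit has at least $\binom\nu2$ elements, and $\binom\nu2\ge2\nu$ because $\nu\ge5$. Hence, after renumbering, $m[x_1]=n[z_1]$ with $m,n$ as stated.

The stabilizer of $P_1$ in $\Gamma$ fixes $[z_1]$, so it fixes $z_1$. The quotient of $\overline S$ by this stabilizer is $\cD$. Thus $z_1=\pi\circ P_1$ for a morphism $\pi$, and $m\iota-n(u\circ\pi)$ is constant on fibers. Finally, $\pi$ induces a map of transitive $\Gamma$-sets $\{P_1,\dots,P_k\}\to\{z_1,\dots,z_\nu\}$. It is bijective because $k<2\nu$.
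\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

It remains to put the given curves into families. Let $C$ be very general. The data $(C,D,\iota)$, together with any given subvariety of $\Pic^d(D)$ or pencil on $D$, are defined over a finitely generated extension of $\overline\QQ$. So they are the fiber, at a $\overline\QQ$-generic point, of a family over an irreducible variety $B$ defined over $\overline\QQ$. The map $B\to\cM_g$ is dominant because $C$ is very general. After shrinking $B$, we are in the setting of Section~\ref{sec:trace}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Subtracting $r$ fixed points embeds $W^r_d(D)$ in $W^0_{d-r}(D)$, so $\dim W^r_d(D)\le d-r$. If $r=0$ or $g-d+r\le0$, then $d-r\le\rho(g,r,d)$ and we are done. Assume therefore that $r\ge1$ and $g-d+r\ge1$.

Let $X$ be a component of $W^r_d(D)$. Suppose that its general member has $r'+1$ sections and a base divisor of degree $e$. The moving parts of the general members form an irreducible family $X'$ of base point free line bundles of degree $d-e$ with $r'+1$ sections, and $\dim X\le\dim X'+e$. Spread out $X'$ and apply Corollary~\ref{c:dimension}. Since $r'\ge r$, we obtain
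$$\dim X\le\rho(g,r',d-e)+e\le\rho(g,r,d).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
A pencil of minimal degree $k$ on $D$ is complete and base point free. Spread it out. Proposition~\ref{p:map} holds over a dense open subset of $B$, hence at some $\overline\QQ$-generic point. All such points are conjugate under $\operatorname{Aut}(\CC/\overline\QQ)$, so the proposition holds for the given $C$ and $D$. We must show that $m=1$.

Suppose that a prime $\ell$ divides $m$, and let $L$ be an $\ell$-torsion line bundle on $C$. It is the pullback by $u$ of an $\ell$-torsion line bundle on $J$. Since $m\iota-n(u\circ\pi)$ is constant and $\ell$ does not divide $n$, the bundle $\pi^*L$ is trivial. So the sections of $K_C\otimes L$ pull back to holomorphic $1$-forms on $D$, and these have trace zero under $D\to\PP^1$.

Fix a general member $Z$ of the pencil, and let $E_0=\pi(Z)$. This is a reduced divisor of degree $k\le g-1$, independent of $L$. The vanishing of the trace shows that $E_0$ fails to impose independent conditions on $K_C\otimes L$. By Serre duality, $L^{-1}(E_0)$ is effective. As this holds for every $L$, some translate $\Theta$ of the theta divisor contains all of $J[\ell]$.

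This is impossible. Indeed, the divisor $[\ell]^*\Theta$ would contain $J[\ell^2]$, which is the group of translations preserving its line bundle. All translates of its defining section under the theta group would then vanish at the origin. The theta group acts irreducibly on the space of sections, so the origin would be a base point of $|[\ell]^*\Theta|$. But this line bundle is the $\ell^2$-th power of an ample line bundle, so it is base point free \cite{mumford}. Hence $m=1$.
\end{proof}

\end{document}
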